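\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{question}[theorem]{\sc Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\wt}{\widetilde}

\title[Listing Anosov flows]{On listing the Anosov and pseudo-Anosov flows of a hyperbolic $3$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that lists, up to isotopy orbit equivalence, all Anosov and pseudo-Anosov flows on a given closed orientable hyperbolic $3$-manifold. In particular, it is decidable whether such a manifold carries an Anosov flow, and whether it carries a pseudo-Anosov flow. The proof shows that every flow has a Birkhoff section whose boundary lies in one of a computable finite set of links. It combines an effective Kneser normal form for stable laminations with a bound on the quadratic variation of leafwise harmonic measure.
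\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to establish the following:

\begin{theorem}[Effective Classification]\label{thm:main}
There is an algorithm which, given a triangulation of a closed orientable hyperbolic $3$-manifold $M$, returns a finite list of pseudo-Anosov flows on $M$ such that every pseudo-Anosov flow on $M$ is isotopy orbit equivalent to one on the list.
\end{theorem}

Anosov flows count throughout as pseudo-Anosov flows without singular orbits. Each flow is returned as a link in $M$ with a fibration of its exterior, from which its singular orbits can be read off. The list may be empty, and it may contain repetitions.

\begin{corollary}[Existence is Decidable]\label{cor:decide}
There are algorithms to decide whether a closed orientable hyperbolic $3$-manifold carries an Anosov flow, and whether it carries a pseudo-Anosov flow.
\end{corollary}

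Finding all Anosov flows on a given manifold is a problem that goes back to Smale. For hyperbolic $3$-manifolds, their number was recently shown to be finite by Bowden-Colin \cite{BC} and by Gabai-Li \cite{GL}. The latter also treat all pseudo-Anosov flows, and flows without perfect fits are treated by Barthelm\'e-Tsang-Zung \cite{BTZ}. Both \cite{BC} and \cite{GL} attach to a flow an object from a finite set, namely a pair of contact structures or of branched surfaces. They then use the rigidity theorem of Barthelm\'e-Frankel-Mann \cite{BFM} to see that this object determines the flow. This does not tell us which objects come from flows, nor how complicated those flows are. One can enumerate flows by their Birkhoff sections, but finiteness alone gives no way of knowing when to stop. We supply the missing bound:

\begin{theorem}\label{thm:links}
From $M$ one can compute finitely many links such that every pseudo-Anosov flow on $M$ has a Birkhoff link isotopic to one of them.
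\end{theorem}

Here a \emph{Birkhoff link} is a finite union of closed orbits such that the flow obtained by blowing them up has a global cross section. The first step is of independent interest:

\begin{theorem}[Effective Normal Form]\label{thm:kneser}
From $M$ one can compute finitely many branched surfaces, none of which carries a closed surface with $\chi\geq0$, such that every pseudo-Anosov flow on $M$ has a stable lamination carried, up to isotopy, by one of them.
\end{theorem}

Gabai \cite{Ga} proved that such a finite set exists, for all essential laminations at once. His proof is not constructive, and L.~Li \cite{Li} asks how to find his normal form algorithmically. Agol and T.~Li \cite{AL} construct branched surfaces for those laminations that are normal with respect to a particular triangulation. This decides whether $M$ has some essential lamination, but the stable lamination of a flow need not be among them.

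\subsection{Outline of Proof}
The attempt to normalise the stable lamination $\Lambda$ may go on forever. It converges to a normal lamination, to which \cite{AL} applies, and $\Lambda$ is recovered from the limit by a bounded change in finitely many solid tori. This gives Theorem \ref{thm:kneser}.

The branched surface makes each leaf of $\wt\Lambda$ a hyperbolic plane, in which we straighten the orbits to geodesics. The angle under which a point sees an orbit is a harmonic function of the point. An integration by parts shows that the quadratic variation of these angles, from leaf to leaf, is almost a transverse invariant measure. There is no such measure, so the variation is bounded (Proposition \ref{prop:variation}). This cuts the orbit space into boundedly many rectangles modulo $\pi_1(M)$, which cross in a Markov fashion. Short cycles of rectangles detect periodic orbits. We show that these orbits form a link of bounded complexity, and that it is a Birkhoff link.

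\subsection*{Relation to other work}
The limit of the normalising isotopies is due to Brittenham \cite{Br}, and Gabai \cite{Ga} describes it in general by sutured manifold evacuation. Section \ref{sec:normal} gives a direct treatment of the case we need. L.~Li \cite{Li} bounds guts by branch equations and recovers orbits from their cables by the JSJ decomposition, and we do the same. The Euler class argument of Corollary \ref{cor:nosurface} appears in \cite{GL}. Following unstable leaves in the circles at infinity of stable leaves is close to the markers of Thurston and Calegari-Dunfield \cite{CD}. The rectangles of Lemma \ref{lem:pairs} are a form of Fried's partial sections \cite{Fr3}. We use neither \cite{BFM} nor the earlier finiteness theorems.

\section{Essential Laminations in Dimension 3}

\textbf{Convention:} $M$ is closed, oriented and hyperbolic, and $\Gamma=\pi_1(M)$. A quantity is \emph{bounded} if it has a bound that can be computed from $M$, independently of the flow. The letter $C$ stands for such bounds. A link or branched surface has \emph{bounded complexity} if it is isotopic to a subcomplex of a bounded subdivision of the given triangulation. Objects of bounded complexity can be listed.

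Our laminations are nowhere dense and have no isolated leaves. A lamination is \emph{essential} if its leaves are $\pi_1$-injective and are not spheres, and its completed complementary regions are irreducible and have no end compressions \cite{GO}. Its leaves then lift to properly embedded planes in $\wt M$. Short transverse arcs are \emph{efficient}: their lifts meet each leaf at most once.

\subsection{Branched surfaces}
A branched surface $B$ is always triangulated, with its branch locus in the $1$-skeleton. Its fibred neighbourhood $N(B)$ is a union of prisms $T\times[0,1]$. A carried lamination $\Lambda$ meets such a prism in $T\times J_T$. After discarding unused triangles, each $J_T$ is a Cantor set and $\partial_hN(B)\subset\Lambda$. The components of a transversal minus $\Lambda$ are \emph{gaps}. The gaps of the fibres of $N(B)$ form the \emph{interstitial bundle}. For any bounded $R$ we can split $B$ along $\Lambda$, keeping its complexity bounded, so that every ball of radius $R$ in a carried surface also occurs in a leaf of $\Lambda$.

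\begin{lemma}\label{lem:LP}
Let $B$ have bounded complexity.
\begin{enumerate}
\item[(a)] If $B$ carries no closed surface with $\chi\ge0$, then every compact triangulated surface $S$ carried by $B$ or by $\wt B$ satisfies
\[\operatorname{area}(S)\le C\big(\operatorname{length}(\partial S)+\max(0,-\chi(S))\big).\]
\item[(b)] If $B$ carries no closed surface, then nonnegative weights that satisfy the branch equations up to an error $e$ have sum at most $Ce$.
\end{enumerate}
\end{lemma}
\begin{proof}
Nonnegative rational solutions of the branch equations are multiples of closed surfaces, and $\chi$ is linear in the weights up to a boundary term. So the error plus $\max(0,-\chi)$ in (a), and the error in (b), are positive on the simplex of weights. Their minima can be computed by linear programming.
\end{proof}

\begin{lemma}\label{lem:regions}
Let $B$ be as in Lemma \ref{lem:LP}(a). Suppose it carries an essential lamination whose complementary regions have cyclic or trivial fundamental groups. Let $F$ be the base of the noncompact components of the interstitial bundle. Then each complementary region is either an $I$-bundle, or the union of a solid torus, its \emph{gut}, and \emph{cusps} $S^1\times[0,\infty)\times I$. These $I$-bundles extend the one over $F$. The guts and the compact interstitial components have bounded complexity.
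\end{lemma}
\begin{proof}
Boundary leaves are planes or annuli. Over an inessential circle of $\partial F$ lies a vertical annulus, which is capped off by two discs in the leaves. This sphere bounds a ball, and we extend the bundle over it. The horizontal boundary of the extended bundle is $\pi_1$-injective and has no compact component, so it consists of whole leaves and half-open annuli. What remains of the region, if anything, is compact and irreducible with infinite cyclic fundamental group, hence a solid torus. It is made of components of $M\setminus N(B)$ and compact interstitial components. The horizontal boundaries of the latter are planar surfaces of bounded total perimeter, so they have bounded area by Lemma \ref{lem:LP}(a).
\end{proof}

\subsection{Normalisation}
We use the two elementary isotopies of an essential lamination $\Lambda$ from \cite{Br,Ga}.
\begin{itemize}
\item \emph{Disc swaps.} Given finitely many balls, glued along faces and with boundaries transverse to $\Lambda$, one can make $\Lambda$ meet the balls in discs and the faces in arcs. Discs in leaves are replaced by discs in the balls, and whole components of the intersection with the boundaries disappear.
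\item \emph{Pushes.} If a disc in a tetrahedron meets an edge twice, one can push it across that edge, together with a stack of parallel discs and whatever lies in between.
\end{itemize}
For a triangulation $\tau$, both moves delete a clopen subset of $\Lambda\cap\tau^1$ and create no new points. The isotopy fixes the surviving points, as well as the arcs and discs all of whose vertices survive.

\begin{theorem}[Agol-Li {\cite[Section 4]{AL}}]\label{thm:AL}
One can compute a triangulation $\tau$ of $M$ whose normal spheres are vertex links, and which has finitely many normal tori, each bounding a solid torus. One can also compute finitely many branched surfaces, carrying no sphere or torus, such that every essential lamination normal to $\tau$ is carried by one of them up to isotopy.
\end{theorem}

This $\tau$ is a one-efficient triangulation of Jaco and Rubinstein. Note that $M$ contains no embedded projective plane or Klein bottle.

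\section{Pseudo-Anosov Flows and Stable Laminations}

\subsection{Bifoliated Planes}
Fix a pseudo-Anosov flow on $M$. It is transitive \cite{BBM}, so the smooth and topological definitions agree up to orbit equivalence \cite{Sh,AT}. The orbit space of its lift to $\wt M$ is a plane $\cP$ with a stable and an unstable singular foliation. We draw these horizontally and vertically. The action of $\Gamma$ on $\cP$ determines the flow up to isotopy orbit equivalence \cite{Ba,BM}. We need two facts, see \cite{Fe,BBM,BM}.
\begin{itemize}
\item[(P1)] Leaves have cyclic stabilisers. If $g\neq1$ preserves a leaf, it fixes exactly one point of it. It contracts one of the two leaves through that point and expands the other. Such points are called \emph{periodic}.
\item[(P2)] Non-separated leaves are preserved by a common nontrivial element. As $M$ is atoroidal, only finitely many leaves are non-separated from a given one.
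\end{itemize}
Non-separation generates an equivalence relation on stable leaves. Each \emph{class} has cyclic stabiliser, because an infinite cyclic subgroup of $\Gamma$ has cyclic commensurator.

A \emph{stable lamination} $\Lambda$ is obtained from the stable foliation by splitting open a nonempty finite set of leaves that includes the singular ones. It is essential, and its complementary regions are $I$-bundles and ideal polygon bundles \cite{Cal}. The orbits in a leaf $L$ of $\wt\Lambda$ form a line $\ell_L\subset\cP$, which is a regular stable leaf or a face of a singular one.
\begin{itemize}
\item[(P3)] For any continuous leafwise conformal structure on $\Lambda$, the Poincar\'e metrics of the leaves vary continuously \cite{Can}. The orbits in $L$ are uniform quasigeodesics with a common forward endpoint $\xi_L$. Their backward endpoints identify $\ell_L$ with $\partial_\infty L\setminus\{\xi_L\}$, and all these endpoints vary continuously.
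\end{itemize}
The quasigeodesic constants are not assumed to be bounded.

\subsection{Birkhoff Links}
Let $\cO$ be a finite union of closed orbits and $\wt\cO\subset\cP$ the corresponding set of points. Blowing up $\cO$ gives a flow on its exterior. Its closed orbits on the boundary tori are the \emph{prong curves}.

\begin{theorem}[Fried \cite{Fr1,Fr2,Fr3}]\label{thm:Fried}
There are finitely many closed orbits of the blown-up flow such that $\cO$ is a Birkhoff link as soon as some class in $H^1(M\setminus\cO;\R)$ is positive on them. In that case $M\setminus\cO$ is hyperbolic, and the flow on it is the pseudo-Anosov suspension flow associated with a fibred face of the Thurston norm ball.
\end{theorem}

The finitely many orbits generate the cone of homology directions. To find them, enlarge $\cO$ to a Birkhoff link \cite{Fr3,Bru} and take the minimal loops of a Markov partition of the monodromy. The same partition shows that, for each prong curve $c$, there are closed orbits $c_n$ which follow $c$ for $n$ turns and close up in a time independent of $n$.

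\begin{definition}
A rectangle $S\subset\cP$ is \emph{balanced} for $\cO$ if $\partial S=\sum_k(g_k\kappa_k-\kappa_k)$, where $g_k\in\Gamma$ and each $\kappa_k$ is an arc with endpoints in $\wt\cO$ and no other periodic point. A point is \emph{covered} by $S$ if finitely many translates of $S$ cover a neighbourhood of it.
\end{definition}

\begin{lemma}\label{lem:balanced}
A balanced rectangle $S$ gives a class $u_S\in H^1(M\setminus\cO)$ which is nonnegative on all closed orbits of the blown-up flow. It is positive on those that lie over points covered by $S$.
\end{lemma}
\begin{proof}
Lift $S$ to a disc in $\wt M$ transverse to the flow, and lift each $\kappa_k$ to an arc. Join the boundary of the disc to these arcs and their translates by strips tangent to the flow. In $M$ the arcs cancel, leaving a $2$-chain with boundary in $\cO$. Its intersection number with a closed orbit outside $\cO$ is the number of lifts of that orbit in $S$. For a prong curve, $u_S(c)=\lim u_S(c_n)/n$. If $c$ lies over a covered point, then the number of lifts of $c_n$ near that point grows linearly with $n$, and so does $u_S(c_n)$.
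\end{proof}

\section{An Effective Normal Form}\label{sec:normal}

\subsection{The limit lamination}
Let $\tau$ be as in Theorem \ref{thm:AL}, and let $\Lambda_0$ be a position of $\Lambda$ that meets the tetrahedra in discs. Cut the edges, at points off $\Lambda_0$, into finitely many efficient arcs, called \emph{segments}. Their number need not be bounded. Fix a finite measure of full support on $\Lambda_0\cap\tau^1$.

To pass from $\Lambda_n$ to $\Lambda_{n+1}$, perform a push that deletes at least half as much measure as any push can, and then disc swaps. If no push is possible, do nothing. The sets $Q_n=\Lambda_n\cap\tau^1$ decrease to a nonempty compact set $Q$. Each point of $\wt Q$ stays on the same leaf of $\wt\Lambda$ throughout.

Each $Q_n$ meets a segment in an interval of $Q_0$. Indeed, the leaf through a point between two survivors separates them, and there is only one place between them where the edge can still cross it. So $Q$ also meets each segment in an interval, whose endpoints we call \emph{critical}. For large $n$, the set $Q_n\setminus Q$ lies arbitrarily close to the critical points.

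Call $x\in Q$ \emph{exceptional} if a lift of $x$ shares a tetrahedron with a critical point whose stable leaf is equal to, or non-separated from, that of $x$. By (P2) there are finitely many exceptional points. We split $\Lambda$ along their leaves where necessary, so that each is accumulated from one side only. This does not affect the moves.

Let $O$ be a neighbourhood of the exceptional points. For large $n$, a disc of $\Lambda_n$ with a vertex outside $O$ has all its vertices in $Q$, since otherwise a limit of such vertices would be exceptional. Such a disc never changes again, and we call it \emph{permanent}. It is normal: if not, a push would delete a definite amount of measure at every stage. Draw the permanent discs linearly, and let $\Omega_\infty$ be the closure of their union as $O$ shrinks. Since exceptional points are one-sided, this is a normal lamination without isolated leaves.

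A \emph{block} is the closure of a component of a tetrahedron minus $\Omega_\infty$. Let $K$ be the union of the finitely many blocks that contain an exceptional point. A leaf of $\wt\Omega_\infty$ is \emph{generic} if it has a vertex on a leaf of $\wt\Lambda$ with no exceptional points. All its vertices then lie on that leaf, its \emph{label}. Generic leaves are dense.

\begin{lemma}\label{lem:limit}
\begin{enumerate}
\item[(a)] For every neighbourhood $U$ of $K$, the lamination $\Lambda$ has a position that agrees with $\Omega_\infty$ outside $U$, with each generic leaf lying there in its label.
\item[(b)] Distinct generic points of a short transversal have distinct labels. The same holds for a fibre of an $I$-bundle end of a complementary region, prolonged slightly on both sides.
\item[(c)] Generic leaves are unbounded planes.
\item[(d)] The fundamental group of each complementary region has cyclic image in $\Gamma$.
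\end{enumerate}
\end{lemma}
\begin{proof}
(a) For large $n$, put the discs with a vertex outside $O$ in their final position. The other discs, of $\Lambda_n$ and of $\Omega_\infty$, lie in complementary pieces that meet $O$. These pieces shrink to $K$ with $O$.

(b) On the edges this is the efficiency of the segments, and holonomy carries it elsewhere. An end meets the edges in infinitely many gaps, and all but finitely many of these lie inside a segment.

(c) A simple edge loop in a generic leaf lies in $\wt\Lambda_n$ for all large $n$, and bounds a disc there. The finite set of vertices of that disc can only decrease, so the disc eventually becomes permanent. Thus the leaf is simply connected. It is not a sphere, as $\Lambda$ has none, and it meets each edge finitely often.

(d) Let $X$ be a compact connected union of blocks in a lifted complementary region, meeting $\wt Q$. Collapsing $\Lambda_n$ onto the stable foliation maps $X$ to a connected subset of the leaf space. This subset contains the finitely many leaves through $X\cap\wt Q$, and for large $n$ it lies in arbitrarily short transversals about them. So these leaves belong to a single class, which the stabiliser of the region preserves.
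\end{proof}

By (b), null-homotopic loops in leaves of $\Omega_\infty$ have trivial holonomy. With (c), this rules out sphere leaves.

Suppose that a torus leaf bounds a solid torus $W$. It is isolated from outside $W$. Otherwise its meridian would lift to a generic leaf and bound a disc outside $W$, giving $M$ an $S^1\times S^2$ summand. Two such solid tori are nested or disjoint, as $\Gamma$ is not cyclic. There are finitely many normal tori, so all these solid tori lie in finitely many maximal ones. Delete these from $\Omega_\infty$, add them to $K$, and call the remaining lamination $\Omega$. Lemma \ref{lem:limit} still holds for $\Omega$, which is nonempty by (d).

\begin{lemma}\label{lem:essential}
The normal lamination $\Omega$ is essential.
\end{lemma}
\begin{proof}
Suppose that a simple loop in a leaf of $\wt\Omega$ bounds no disc there. Its lifts to nearby generic leaves bound discs with the same perimeter, whose areas must tend to infinity. Averaging them gives a transverse invariant measure on $\Omega$ with $\chi=0$. Its normal coordinates are a limit of rational solutions with the same support and $\chi=0$. This support contains no vertex link, since the innermost triangles would form a sphere leaf. So the rational solutions are weighted unions of disjoint normal tori. As there are finitely many normal tori, so is the limit. The leaves in the support of a measure are determined by its coordinates, so $\Omega$ has a torus leaf. This is a contradiction, and the leaves are $\pi_1$-injective.

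A sphere in the complement of $\Omega$ bounds a ball in $M$, which contains no leaf by (c). An end compression would put both sides of an end on one leaf of $\wt\Omega$. Nearby generic leaves would then meet a prolonged fibre twice, contrary to (b).
\end{proof}

\subsection{Recovering the stable lamination}
\begin{proof}[Proof of Theorem \ref{thm:kneser}]
After an isotopy, which we also apply to $K$, the lamination $\Omega$ is carried by a branched surface $B_0$ from Theorem \ref{thm:AL}. By Lemmas \ref{lem:limit}(d) and \ref{lem:essential}, we may apply Lemma \ref{lem:regions}.

Consider each of the finitely many complementary regions $G$ that meet $K$. If $G$ is an $I$-bundle, let $V$ be a sub-bundle over a disc, annulus or M\"obius band that contains $K\cap G$ and $G\setminus N(B_0)$. Otherwise let $V$ be the gut, and pull $K\cap G$ into $V$ by an isotopy along the leaves of $\Omega$.

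Thicken $V$ to a neighbourhood $U$ of $K\cap G$ as follows. Each component of $\partial V\cap\Omega$ is a disc, or becomes one when cut along a spanning arc. Add over it a thin stack of plaques of $\Omega$, ending in a gap. Then $\Omega$ meets $\partial U$ only in vertical annuli across the ends of $G$, and in one vertical step over each spanning arc. If $U$ is a solid torus, choose a meridian disc whose boundary avoids the steps and crosses the vertical annuli along fibres.

Put $\Lambda$ in the position of Lemma \ref{lem:limit}(a). If the stacks are thin, the fibres of the annuli and steps are efficient for $\Lambda$, by Lemma \ref{lem:limit}(b) and the density of generic leaves. Use disc swaps to make $\Lambda$ meet the meridian discs in arcs and the remaining balls in discs. Outside the sets $U$ we still have $\Lambda\subset\Omega$.

Suppose that $G$ is an $I$-bundle. The boundary of the meridian disc, if there is one, meets $\Lambda$ in two efficient fibres. Generic leaves of $\Omega$ run from one to the other, joining points with the same label. So the arcs of $\Lambda$ join the same points as those of $\Omega$. The discs of $\Lambda$ in $U$ are then isotopic to discs of $\Omega$, and $B_0$ already carries $\Lambda$ there. We forget these sets $U$.

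The remaining sets $U$ come from guts. They and their meridian discs have bounded complexity, whatever the thickness of the stacks. The boundary of a meridian disc meets $\Lambda$ in boundedly many efficient fibres, so its arcs fall into boundedly many parallel families. Thus $\Lambda$ meets the boundary of each ball in curves carried by a bounded train track with efficient ties. Each curve crosses a tie at most once, so the discs also fall into boundedly many parallel families. Replacing $B_0\cap U$ by one \emph{inner disc} for each family gives a branched surface $B_1$ of bounded complexity that carries $\Lambda$.

Let $R$ be an integer, to be chosen. Make the stacks so thin that every leaf leaving a vertical annulus follows a boundary leaf into the cusp along a fixed path of $R$ triangles, with the stacks over these triangles disjoint from each other and from the sets $U$. Split $B_1$ to a branched surface $B$ so that balls of radius $2R$ in carried surfaces occur in $\Lambda$.

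Suppose that $B$ carries a closed surface $\Sigma$ with $\chi(\Sigma)\geq0$, which uses $w$ inner discs. Then $w>0$ by the choice of $B_0$. The part $\Sigma_0$ of $\Sigma$ outside the sets $U$ is carried by $B_0$, has perimeter at most $Cw$, and has $\chi(\Sigma_0)\ge-w$. So its area is at most $Cw$ by Lemma \ref{lem:LP}(a). On the other hand, each inner disc meets a vertical annulus, so the paths into the cusps give $\Sigma_0$ area at least $Rw/C$. These constants do not depend on $R$, so a bounded $R$ gives a contradiction.

It remains to list the branched surfaces of the resulting bounded complexity, and to discard by linear programming those that carry a surface with $\chi\ge0$.
\end{proof}

\section{Angle Functions}

From now on $\Lambda$ is carried by a branched surface $B$ from Theorem \ref{thm:kneser}. Make each triangle a unit equilateral triangle. This gives the leaves a conformal structure, which we keep when we split $B$.

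\begin{lemma}\label{lem:metric}
In a leaf of $\wt\Lambda$, triangles have bounded Poincar\'e diameter, and Poincar\'e balls of bounded radius meet boundedly many triangles. Let $\rho$ be the Poincar\'e density and $d$ the flat distance to the vertices. Then $\rho$ and $|\nabla\log\rho|$ are at most $C/d$, and $1/\rho$ is bounded in terms of $1/d$.
\end{lemma}
\begin{proof}
The Schwarz lemma and Koebe's distortion theorem give the bounds on diameters, $\rho$ and $\nabla\log\rho$. Uniformise the leaf by a disc. Let $A(r)$ and $l(r)$ be the flat area and perimeter of $\{|z|\le r\}$. Lemma \ref{lem:LP}(a) gives $A\le Cl$, and Cauchy-Schwarz gives $l^2\le2\pi rA'$. Integrating, $A(r)\le C/\log(1/r)$. Hence $l(r')$ is bounded for some $r<r'<(1+r)/2$. A disc of bounded area and perimeter meets boundedly many triangles. Finally, if $\rho$ were very small somewhere, distortion along chains of vertex stars would put too many triangles in a unit ball.
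\end{proof}

Uniformise a leaf $L$ of $\wt\Lambda$ by the upper half-plane, with $z(\xi_L)=\infty$. For $x\in\ell_L$, the \emph{geodesic of $x$} is the vertical line over $z(x)$. The \emph{angle function} of $x$ is
\[h_L(q,x)=\tfrac1\pi\arg\big(z(q)-z(x)\big),\qquad q\in L.\]
This is the harmonic measure, seen from $q$, of the part of $\ell_L$ on one side of $x$. It is harmonic in $q$ and monotone in $x$, and it equals $1/2$ on the geodesic of $x$. Leaves through the same prism will be oriented alike. In the rest of this section $\varepsilon>0$ is rational, and bounds may depend computably on it.

\subsection{Filling the gaps}

\begin{lemma}\label{lem:gaps}
After a bounded splitting of $B$, the lamination $\Lambda$ extends to a foliation $\cF$ of a closed set containing $N(B)$, transverse to the fibres, whose leaves have continuously varying angle functions and geodesics. A new leaf between $L$ and $L'$ has a geodesic for each $x\in\ell_L\cap\ell_{L'}$. If $L$ and $L'$ bound a gap of the fibre over $q$, then:
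\begin{enumerate}
\item[(a)] every $x\in\ell_L$ with $\varepsilon<h_L(q,x)<1-\varepsilon$ is nonsingular and lies on $\ell_{L'}$;
\item[(b)] the angle function of $x$ at $q$ varies by at most $\varepsilon$ across the gap.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:regions} to $\Lambda$. A region coming from a regular leaf lifts to a product $H\times[0,1]$ that extends the bundle over $F$, with $H=L$.

For a region coming from a singular leaf, each cusp begins along a curve of bounded length in a boundary annulus. By Lemma \ref{lem:metric}, closed geodesics in leaves have length at least $1/C$, so this curve is at bounded distance from the core geodesic. Lengthen or shorten the cusps so that they begin along the core geodesics and are otherwise disjoint. Each then lifts to a product $H\times[0,1]$, where $H$ is the half of $L$ over $\ell_L\cap\ell_{L'}$.

Foliate these products by the surfaces $H\times\{\theta\}$. The conformal structures for $\theta=0$ and $\theta=1$ are quasiconformally equivalent. They agree on $F$, outside a bounded neighbourhood of $\partial F$. Interpolate between them pointwise, along geodesics in the space of conformal structures, and uniformise $H\times\{\theta\}$, first doubling it if it is a half-plane. The result is continuous in $\theta$ by the Ahlfors-Bers theorem. The ideal boundaries are all identified. This identification matches the points of $\ell_L\cap\ell_{L'}$, because the product structure is at finite distance from the one that is collapsed to recover the stable foliation.

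Let $q\in F$ be at distance $R$ from $\partial F$. In $L$, the bounded neighbourhood of $\partial F$ consists of boundedly many orbits of triangles under the cyclic stabiliser of $L$. Each orbit has at most $C(r+1)$ triangles within Poincar\'e distance $r$ of $q$. Brownian motion from $q$ hits a triangle at distance $r$ with probability at most $Ce^{-r}$. So for a bounded $R$, with probability at least $1-\varepsilon$, it stays forever where all the conformal structures agree. It then converges to a point of $\ell_L\cap\ell_{L'}$ that does not depend on $\theta$. This gives (a) and (b) at $q$.

Now split $B$ along the compact interstitial components and along the $R$-neighbourhood of $\partial F$. The estimate improves as $R\to\infty$, and only finitely many gaps of a fibre lie within a given distance of $\partial F$. This gives continuity where gaps accumulate.
\end{proof}

\begin{corollary}\label{cor:nosurface}
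After this splitting, $B$ carries no closed surface.
\end{corollary}
\begin{proof}
The direction of $\xi$ is a nowhere zero section of $T\cF$. The tangent bundle of a carried surface is isomorphic to the restriction of $T\cF$, so the surface would have $\chi=0$.
\end{proof}

\subsection{Quadratic variation}
The vertex stars in leaves of $\Lambda$ with a given image in $B$ form a \emph{box} $\beta=\mathrm{St}_\beta\times J_\beta$. There are boundedly many boxes. At each corner of a triangle $T$, the sets $J_\beta$ partition $J_T$ into clopen intervals.

Fix a partition of unity $(\psi_v)$ on the leaves, indexed by the vertices and given by the same symmetric formula on every triangle. We take $\psi_v$ smooth, locally constant near the vertices, and compactly supported in the open star of $v$. We also ask that $\{\psi_v>1/4\}$ be a connected Lipschitz domain. It contains a small central disc in each triangle of the star.

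Let $t<t'$ be leaves in a common prism or box. A \emph{difference function} for $[t,t']$ is a function
\[D(q)=|h_t(q,x)-h_{t'}(q,x')|,\]
where $x\in\ell_t$ and $x'\in\ell_{t'}$ lie on a common unstable leaf.

Difference functions are uniformly small when $[t,t']$ is short. To see this near a leaf $t_0$, cut $\ell_{t_0}$ at finitely many regular points into intervals of small harmonic measure. The unstable leaves through these points cut the nearby lines into intervals of almost the same measures, by (P3). The points $x$ and $x'$ lie in corresponding intervals. This argument gives no bound, which is the point of the next result.

\begin{proposition}\label{prop:variation}
Let $q\in\mathrm{St}_\beta$ be at distance at least $\varepsilon$ from the centre $v$, with $\psi_v(q)\ge0.3$. Then $J_\beta$ contains only boundedly many non-overlapping intervals that have a difference function with $D(q)\geq2\varepsilon$.
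\end{proposition}
\begin{proof}
For an interval $J$ of leaves, put
\[V_J(q)=\sup\sum_k\big(D_k(q)-\varepsilon\big)_+^2,\]
over all finite families of non-overlapping subintervals of $J$ and difference functions $D_k$ for them. By the remark above, the number of nonzero terms has a finite maximum. Hence $V_J$ is finite and locally Lipschitz in conformal coordinates. If $J$ is cut into two intervals $J'$ and $J''$, then
\begin{equation}\label{eq:add}
0\le V_J-V_{J'}-V_{J''}\le1 .
\end{equation}
The functions $(D_k-\varepsilon)_+$ are nonnegative and subharmonic. So is their $\ell^2$-norm, and so is $W_\beta=\sqrt{V_{J_\beta}}$. Therefore $\Delta W_\beta^2\geq2|\nabla W_\beta|^2$ as distributions. Using \eqref{eq:add} and $\sum_v\psi_v=1$,
\[2\sum_\beta\int\psi_v|\nabla W_\beta|^2\le\sum_\beta\int V_{J_\beta}\,\Delta\psi_v
\le\sum_T\int_TV_{J_T}\sum_{v\in T}\Delta\psi_v+C=C .\]
By the Poincar\'e inequality, there are constants $a_\beta\geq0$ with $\int_{\psi_v>1/4}|W_\beta-a_\beta|^2\le C$.

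Let $\mu=\sum a_\beta^2$, and let $w_T$ be the mean of $V_{J_T}$ on the central disc of $T$. By \eqref{eq:add}, $w_T$ is within $C(1+\sqrt\mu)$ of the sum of the $a_\beta^2$ at any one corner of $T$. Each box that contains a given edge has one triangle on each side of it. So the $w_T$ satisfy the branch equations up to $C(1+\sqrt\mu)$. Corollary \ref{cor:nosurface} and Lemma \ref{lem:LP}(b) give $\mu\le C(1+\sqrt\mu)$. Thus $\mu$ is bounded, and so is the $L^2$-norm of $W_\beta$ on $\{\psi_v>1/4\}$. The mean value inequality now bounds $V_{J_\beta}(q)$, to which each interval in the statement contributes at least $\varepsilon^2$.
\end{proof}

It follows that $J_\beta$ can be cut into boundedly many clopen intervals in which all difference functions satisfy $D(q)\le3\varepsilon$. Indeed, start from the bottom, and mark a leaf each time this bound is about to fail since the last mark. There are boundedly many marks, and we surround each by a short clopen interval. Since bounded harmonic functions are uniformly Lipschitz, taking a finite net of points $q$ gives the same conclusion on a closed disc of such points, with $4\varepsilon$ in place of $3\varepsilon$.

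\section{Detecting Periodic Orbits via Rectangles}

\subsection{Charts}
Subdivide the triangles into equilateral triangles of side $\delta$. A \emph{site} is a vertex of the subdivision at distance at least $\sqrt\delta$ from the original vertices. The circles of radius $0.49\,\delta$ about the sites are disjoint.

By Lemma \ref{lem:metric}, geodesics near a site have flat curvature at most $C/\sqrt\delta$, so they are almost straight at scale $\delta$. Every long straight segment passes within $0.435$ of a point of the unit triangular lattice, because $\sqrt3/4<0.435$. So we can fix a computable $\delta$ for which the circles are strictly convex in the Poincar\'e metric, and every geodesic passes within $0.44\,\delta$ of a site in each time interval of some bounded length $T_0$.

The \emph{offset} of a geodesic at a site is its signed flat distance from the site, divided by $\delta$. Near a site, geodesics are level curves of angle functions whose gradients are bounded below. Apply Lemma \ref{lem:gaps} and Proposition \ref{prop:variation} with a sufficiently small computable $\varepsilon$. They cut the leaves through each site into boundedly many clopen intervals $J$ with the following property. As a point with offset at most $0.6$ in absolute value moves along its unstable leaf through $J$, gaps included, its geodesic moves very little near the site in the $C^1$ sense. In particular its offset changes by less than $\eta=10^{-3}$.

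A \emph{chart} $i$ is a site of $\wt B$ together with one of these intervals $J_i$. The number $m$ of charts modulo $\Gamma$ is bounded.

Take a point on the bottom leaf of $J_i$ with offset $s\in[-0.48,0.48]$. Its unstable leaf meets $\ell_t$ for every $t\in J_i$. Indeed, it continues locally by the product structure and across gaps by Lemma \ref{lem:gaps}(a). It continues to limit leaves by (P3), as its offset stays small. These unstable segments are the \emph{verticals} of a rectangle $R_i\subset\cP$ without singular points in its interior. They form an interval $U_i$. The parts $s<-0.45$, $|s|\le0.45$ and $s>0.45$ are the \emph{left margin}, the \emph{core} $R_i^c$ and the \emph{right margin}. We say that $x\in\ell_L$ is \emph{centred} in $i$ if $L\in J_i$ and the offset of $x$ is at most $0.44$ in absolute value.

Moving forward along a geodesic shrinks a given interval of $\ell_L$ exponentially, as measured by offsets. So there is a bounded $T_1\geq3T_0$ with the following property. If $L\in J_i$, $x\in R_i\cap\ell_L$, and $x$ is centred in a chart $j$ at least $T_1$ later, then the offsets of $R_i\cap\ell_L$ in $j$ fill an interval shorter than $\eta$.

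Draw an edge $i\to j$ if some leaf $L\in J_i\cap J_j$, its \emph{witness}, has the two sites within distance $4T_1$, and has $R_i\cap\ell_L$ in the interior of the core or of one margin of $R_j\cap\ell_L$. The edge is \emph{central}, \emph{left} or \emph{right} accordingly. This graph has bounded size modulo $\Gamma$, and:
\begin{itemize}
\item[(G1)] If $L\in J_i$ and $x\in R_i\cap\ell_L$, there is a central edge from $i$ to every chart in which $x$ is centred between $T_1$ and $3T_1$ later.
\item[(G2)] Every chart has an incoming left edge and an incoming right edge. To find them, follow the points with offsets $\mp0.465$ backwards.
\item[(G3)] Modulo $\Gamma$, the graph of central edges is strongly connected. This follows from (G1), applied to a forward dense orbit on an unsplit leaf.
\end{itemize}

\subsection{Dynamics of Cycles}
Along a directed path from $i$, the verticals of $R_i$ can be prolonged through each successive rectangle. The union over all paths is a product region $U_i\times Y_i$, where $Y_i$ is an interval of \emph{heights}. It need not be relatively compact. Let $\overline Y_i$ be $Y_i$ with its two ends added. An edge $i\to j$ gives inclusions $U_i\subset\operatorname{int}U_j$ and $Y_j\subset Y_i$.

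A \emph{cycle} at $i$ is an element $g\in\Gamma$, with a nontrivial path from $i$ to $gi$, such that the maps $g^{-1}\colon U_i\to\operatorname{int}U_i$ and $g\colon Y_i\to Y_i$ preserve orientation. The last condition can always be achieved by squaring. Products of cycles at $i$ are cycles at $i$.

Let $u_-(g)\le u_+(g)$ be the extreme fixed verticals of $g$ in $U_i$, and let $p_\pm(g)$ be the periodic points on their unstable leaves.

\begin{lemma}\label{lem:cycle}
All heights converge under $g$ to a single point $y(g)\in\overline Y_i$, which is the height of $p_\pm(g)$ on $u_\pm(g)$. The stable leaf of $p_+(g)$ crosses the unstable leaves of all verticals to the right of $u_+(g)$, and likewise for $p_-(g)$ on the left. If $y(g)\in Y_i$, then $p_-(g)=p_+(g)$.
\end{lemma}
\begin{proof}
Let $v$ be a vertical to the right of $u=u_+(g)$. Then $g^{-n}v\to u$. So for large $n$, the leaf of $g^{-n}v$ crosses a stable ray of $p=p_+(g)$, at a point tending to $p$. This ray is $g$-invariant, so the leaf of $v$ crosses it too, and $g$ expands it. By (P1), $g$ contracts the leaf of $u$ to $p$. The left side is similar. The last claim holds because a stable leaf contains at most one periodic point.
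\end{proof}

Call a cycle \emph{short} if its length is at most $12m$. Let $\cO$ be the union of the closed orbits given by the points $p_\pm(g)$ of all short cycles.

\subsection{The short orbits form a bounded link}
A \emph{cabling} of a link replaces each component either by itself or by an essential non-meridional simple curve on the boundary of its tubular neighbourhood.

\begin{proposition}\label{prop:bounded}
Some cabling of $\cO$ has bounded complexity.
\end{proposition}
\begin{proof}
The orbits themselves might be long in $B$, so we first move them within their unstable leaves.

For an unstable leaf $u$, let $A_u$ be the union of the geodesics of $\wt\cF$ that belong to points of $u$. If $u$ is singular, use just one closed prong. By the continuity in Lemma \ref{lem:gaps}, $A_u$ is a locally flat surface. Distinct leaves give disjoint surfaces. If $u$ contains a periodic point $p$, then $A_u$ covers an injectively immersed annulus or M\"obius band in $M$. This contains the closed geodesic of $p$ in a leaf of $\Lambda$. That geodesic is a core of the leaf, so it is isotopic there to the orbit of $p$, or to a cable of it if the leaf was split.

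Let $g$ be a short cycle and $u=u_\pm(g)$. In every chart on the path of $g$, the geodesics of $u$ have offset less than $0.49$ in absolute value, so they enter the circle about the site. For each edge of the path, take the \emph{horizontal arc} of the geodesic of $u$, in a witness, between its entry points into the two circles. In each chart, join the arriving arc to the departing one by the \emph{vertical arc} of entry points, across the intervening leaves of $\cF$. This gives an essential loop in the image of $A_u$ in $M$.

Take one such loop for each orbit of $\cO$, and let $X$ be their union, a finite graph. Each loop contains a simple essential loop. This is isotopic, within a compact part of its annulus or M\"obius band, to the closed geodesic or to a curve that is a cable of the same orbit. These compact parts are disjoint. So $X$ contains a link isotopic to a cabling of $\cO$, and it suffices to bound the complexity of $X$.

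The graph $X$ has boundedly many horizontal and vertical arcs. The vertical arcs over one circle are transverse to the leaves, are disjoint unless they overlap, and stay on the side of the circle where the geodesics enter. So an isotopy along the circles, by less than a full turn, puts them in fibres of $N(B)$.

Now consider one of the boundedly many leaves that contain horizontal arcs. These arcs have bounded Poincar\'e length, and a geodesic meets each lifted circle at most twice. So the circles cut their union into boundedly many disjoint subarcs. Fix a triangulation of $B$ containing the circles. By Lemma \ref{lem:metric}, each subarc is homotopic, in the leaf cut along the circles, to an arc that crosses boundedly many edges. Disjoint arcs in a surface can be tightened simultaneously. The isotopy extends to a thin neighbourhood of its support, fixing the cylinders over the circles.

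After this, $X$ is determined by a bounded list of edges crossed, and by the order of boundedly many points along edges and fibres. So it has bounded complexity.
\end{proof}

\subsection{The short orbits form a Birkhoff link}

\begin{lemma}\label{lem:pairs}
Let $a$ and $b$ be cycles at $i$ of length at most $6m$.
\begin{enumerate}
\item[(a)] If $u_+(a)<u_-(b)$ and $y(a)\neq y(b)$, then the interior of the rectangle with opposite corners $p_+(a)$ and $p_-(b)$ is covered by a balanced rectangle.
\item[(b)] Every point of $U_i\times\operatorname{int}Y_i$ strictly between $u_-(a)$ and $u_+(a)$ is covered by a balanced rectangle.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The rectangle exists by Lemma \ref{lem:cycle}. Write it as $[0,1]^2$, with $p_+(a)=(0,0)$ and $p_-(b)=(1,1)$. Horizontally, $a^{-1}$ contracts it to $0$ and $b^{-1}$ to $1$. Vertically, $a$ contracts it to $0$ and $b$ to $1$. So $ba$ has an interior fixed point $w$, which lies in $\wt\cO$. The points $w$ and $w'=aw$ have first coordinates $x=a^{-1}x'<x'=b^{-1}x$.

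Let $\kappa$ run horizontally from $(0,0)$ and then vertically to $w$. Let $\kappa'$ run horizontally from $(1,1)$ and then vertically to $w'$. Then $S=[x,x']\times[0,1]$ has boundary $(a\kappa-\kappa)+(b\kappa'-\kappa')$, so it is balanced. The rectangles $a^{-k}S$, $k\geq0$, cover $(0,x']\times[0,1]$, and the rectangles $b^{-k}S$ cover $[x,1)\times[0,1]$.

(b) Here $y(a)$ is an end of $Y_i$. Choose a height $y$, farther from $y(a)$ than the given point, whose stable leaf has no periodic point. Let $\kappa$ run along $u_-(a)$ from $p_-(a)$ to height $y$, then across, and then along $u_+(a)$ to $p_+(a)$. Up to sign, $a\kappa-\kappa$ bounds the rectangle between the heights $y$ and $ay$. Its translates by powers of $a$ cover the point.
\end{proof}

\begin{lemma}\label{lem:ends}
Each end of $Y_i$ equals $y(g)$ for a cycle $g$ of length at most $2m$, based at a chart reached from $i$ by a path of length at most $2m$.
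\end{lemma}
\begin{proof}
Let $Y_i^n$ be the compact interval of heights reached by paths of length at most $n$. By (G1), $Y_i^n\subset Y_i^{n+1}=\bigcup_{i\to j}Y_j^n$.

Fix $n$. For each chart and each of its two vertical directions, choose equivariantly an edge that attains the corresponding end of $Y^{n+1}$. Along the chosen edges, that end of $Y^n$ never moves inwards. There are only $2m$ states modulo $\Gamma$. So following these edges from $i$, we take a path and then repeat a cycle $g$, both of length at most $2m$. The ends converge to $y(g)$, so $y(g)$ is at or beyond the chosen end of $Y_i^n$.

One such path and cycle serve for infinitely many $n$. Since $y(g)\in\overline Y_i$, it is the end of $Y_i$.
\end{proof}

\begin{lemma}\label{lem:covered}
Every periodic point $x\in\operatorname{int}R_i^c$ is covered by a balanced rectangle.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:ends} to the top of $Y_i$, obtaining a path to a chart $j$ and a cycle $g$ at $j$. By (G2) and (G3), this path extends by at most $m$ edges to a translate of $i$, ending with a left edge. It also extends in the same way with a right edge. Squaring gives cycles $a$ and $b$ at $i$, of length at most $6m$. Their fixed verticals lie in the left and right margins respectively, and $y(a),y(b)\in\overline Y_j$. The bottom of $Y_i$ gives cycles $a'$ and $b'$ in the same way.

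A stable leaf contains at most one periodic point, so the height of $x$ differs from those of these four cycles. If it lies between the height of a left cycle and that of a right cycle, apply Lemma \ref{lem:pairs}(a). Otherwise all four lie on the same side of it, say below.

Then $x\in U_j\times\operatorname{int}Y_j$. Permuting their paths cyclically makes $a$ and $b$ cycles at $j$, with the same fixed verticals and heights. The point $x$ is not on a fixed vertical of $g$: it would then be fixed by $g$, which moves all interior heights. If $x$ is between $u_-(g)$ and $u_+(g)$, apply Lemma \ref{lem:pairs}(b). If it is to the right of both, apply Lemma \ref{lem:pairs}(a) to $g$ and $b$. If it is to the left of both, apply it to $a$ and $g$.
\end{proof}

Let $\wt Z=\cP\setminus\bigcup_i\operatorname{int}R_i^c$. This set contains the singular points.

\begin{lemma}\label{lem:Z}
The set $\wt Z$ comes from a sublink $Z\subset\cO$. There is a class $v\in H^1(M\setminus\cO;\R)$ that is positive on the prong curves of $Z$.
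\end{lemma}
\begin{proof}
Let $x\in\wt Z\cap\ell_L$. Then $L$ is the top or the bottom leaf of every chart along $L$ in which $x$ is centred. These charts therefore fall into at most $2m$ orbits of the stabiliser of $L$. So the geodesic of $x$ stays near the axis of this cyclic group, and $x$ is periodic. By (G1) it is fixed by a cycle of length at most $2m$. Thus $x\in\wt\cO$.

Let $\widehat\cP$ be the universal cover of $\cP\setminus\wt Z$, on which $\pi_1(M\setminus Z)$ acts. The sets $\operatorname{int}R_i^c$ lift to an open cover of $\widehat\cP$. The two cores of a central edge overlap in an open rectangle, so central edges lift too. Take a point of $\widehat\cP$ on an unsplit stable leaf. By (G1), all lifted cores containing it lie in one component of the lifted graph. Such points are dense, so the lifted graph is connected. Hence the fundamental group of the graph of central edges modulo $\Gamma$ surjects onto $\pi_1(M\setminus Z)$.

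By (G3), simple directed loops span the homology of this graph. The square of such a loop is a short cycle $g$, and the leaf of $u_+(g)$ passes through all its cores. So the corresponding element of $\pi_1(M\setminus Z)$ is represented by a loop in the unstable leaf of an orbit of $\cO$. It follows that $H_1(M\setminus Z;\R)$ is spanned by the orbits of $\cO\setminus Z$ and the prong curves of $Z$.

In particular, the sum of the meridians of $Z$, with any chosen signs, is homologous to a combination of these curves. The homology gives a relative $2$-cycle in the exterior of $\cO$. Its boundary on each torus of $Z$ is the signed meridian plus a multiple of the prong curve. For suitable signs it meets every prong curve of $Z$ positively.
\end{proof}

\begin{proposition}\label{prop:Birkhoff}
The link $\cO$ is a Birkhoff link.
\end{proposition}
\begin{proof}
Consider the finitely many orbits of Theorem \ref{thm:Fried}. By Lemmas \ref{lem:balanced} and \ref{lem:covered}, some finite sum $u$ of classes $u_S$ is nonnegative on all of them, and positive on those that are not prong curves of $Z$. With $v$ as in Lemma \ref{lem:Z}, the class $v+ku$ is positive on all of them for large $k$.
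\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem \ref{thm:links}]
By Propositions \ref{prop:bounded} and \ref{prop:Birkhoff}, every pseudo-Anosov flow has a Birkhoff link $\cO$ with a cabling of bounded complexity. The exterior of $\cO$ is hyperbolic, so it is the unique hyperbolic piece in the JSJ decomposition of the exterior of the cabling.

List all links of that complexity, and compute the JSJ decompositions of their irreducible exteriors \cite{JT}. Whenever there is a unique hyperbolic piece, and its complement in $M$ is a union of solid tori, record the link formed by their cores.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:decide}]
For each link of Theorem \ref{thm:links}, compute the Thurston norm ball of its exterior, and a taut surface in each top-dimensional cone \cite{TW}. Decide which of these surfaces are fibres, and find their monodromies \cite{JT}. For each monodromy, compute an invariant train track \cite{BH}. This gives the interior singularities and the stable prong curves on the boundary.

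Keep the fibration if each meridian of the link meets the union of the stable prong curves at least twice. Collapsing the boundary tori along meridians then turns the suspension into a pseudo-Anosov flow on $M$, and these intersection numbers are the numbers of prongs of the new closed orbits \cite{Fr3,BM}. Return the flows obtained in this way.

Any pseudo-Anosov flow on $M$ has, after an isotopy, one of our links as a Birkhoff link. By Theorem \ref{thm:Fried}, outside the link it is the suspension flow of one of the fibred faces. This face passes the test above. The given flow and the returned one then have equivariantly homeomorphic orbit spaces, so they are isotopy orbit equivalent.

Finally, $M$ carries a pseudo-Anosov flow if and only if the list is nonempty. It carries an Anosov flow if and only if some flow on the list has no singular orbit, since such a flow has a smooth Anosov model \cite{Sh}.
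\end{proof}

\section{Outlook: Further Questions}

We have made no attempt to estimate the running time.

\begin{question}[Size of Birkhoff Links]
Is the complexity of the links in Theorem \ref{thm:links} at most exponential in the number of tetrahedra of $M$?
\end{question}

Hyperbolicity enters through Theorem \ref{thm:AL} and the cyclic stabilisers of classes. On a toroidal manifold, the weights in the proof of Proposition \ref{prop:variation} can grow along carried tori.

\begin{question}[Toroidal Manifolds]
Can this growth be removed by Dehn twists, so as to list the pseudo-Anosov flows on any closed $3$-manifold up to orbit equivalence?
\end{question}

\end{document}
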